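\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bl}{\boldsymbol{\lambda}}

\begin{document}

\title{Symplectic resolutions of arbitrary orbifolds,\\ Lefschetz property and formality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every symplectic orbifold, of any dimension and with any isotropy, can be resolved into a smooth symplectic manifold. The exceptional set is a normal crossing divisor, and it is symplectic over each compact component of the singular set. For a compact orbifold the resolution keeps the fundamental group and non-formality, and it keeps the Lefschetz property when the twisted sectors have that property. We also prove that a non-formal simply connected compact symplectic $8$-manifold with the Lefschetz property and second Betti number $b$ exists if and only if $b\geq 3$.
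\end{abstract}

\section{Introduction}

In \cite{CFM}, Cavalcanti, Fern\'andez and Mu\~noz resolved the symplectic orbifolds whose singularities are isolated. Building on \cite{FM}, they used this to find a simply connected compact symplectic $8$-manifold which has the Lefschetz property and is not formal. Non-isolated singularities have since been resolved in three situations. Niederkr\"uger and Pasquotto \cite{NP1,NP2} treated quotients of presymplectic manifolds by tori, with compact singular set; there the isotropy groups are abelian. Mu\~noz and Rojo \cite{MuR} treated singular sets made of disjoint submanifolds, each with constant isotropy. Chen \cite{Chen}, and Mart\'{\i}n-Merch\'an and Rojo \cite{MMR}, treated dimension $4$. As far as we know, the general case has remained open, even for the quotient of a compact symplectic $6$-manifold by a finite group.

Here we prove that every symplectic orbifold has a symplectic resolution supported in any given neighbourhood of its singular set (Theorem \ref{thm:main}). The definition in \cite{CFM}, unlike that in \cite{NP2}, also asks that the exceptional set be a union of symplectic submanifolds. We obtain this, with normal crossings, whenever the connected components of the singular set are compact. That covers all compact orbifolds and all those of \cite{CFM}. Over a non-compact component we do not know whether the exceptional set can be made symplectic.

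The resolution has two stages. In the first we blow up until the isotropy groups are detected by finitely many characters. This idea is taken from the destackification of Bergh and Rydh \cite{Bergh,BR}, which Abouzaid and Bai \cite{AB} adapted to normally complex orbifolds, with no symplectic form involved. In the second we discard the characters one at a time, by a version of the weighted blow-up of \cite{NP2}. Throughout we carry a tamed almost complex structure, for which the exceptional divisors are complex. This makes symplectic normal forms along their intersections unnecessary.

We then extend the result of \cite{CFM} that resolution preserves the Lefschetz property. It holds for every compact orbifold whose twisted sectors have that property (Theorem \ref{thm:lef}). Finally we sharpen the $8$-dimensional example of \cite{CFM}, which has $b_2\geq 97$. We construct examples with any $b_2\geq 3$ (Theorem \ref{thm:example}), and by a theorem of Cavalcanti \cite{Cav1} no smaller value can occur.

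Section \ref{sec:orb} fixes the terminology and describes the neighbourhood of a centre of blow-up. Section \ref{sec:res} contains the resolution. The Lefschetz property and formality are studied in Section \ref{sec:lef}, and the examples are in Section \ref{sec:ex}.

\section{Orbifolds and divisors}\label{sec:orb}

\subsection{Almost complex and symplectic orbifolds}

Orbifolds are Hausdorff, second countable and without boundary. Each point $x$ of an orbifold $M$ is the centre of a chart $V/G_x$, where $V$ is a ball in a faithful representation $T_x$ of the finite isotropy group $G_x$. The {\it singular set} is $\Delta=\{x\,|\,G_x\neq 1\}$. It may have codimension $2$.

A {\it suborbifold} is a closed subset whose preimage in every chart is a submanifold, which we denote by the same letter. A suborbifold keeps the groups $G_x$, even if they do not act on it effectively. Bundles, connections and tensors are given equivariantly in the charts. Cohomology has real coefficients unless otherwise stated. It is computed by orbifold forms, and satisfies Poincar\'e duality in the compact oriented case \cite{Satake}.

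A $2$-form $\omega$ {\it tames} an almost complex structure $J$ if $\omega(\xi,J\xi)>0$ for all $\xi\neq 0$. Every symplectic form tames some $J$. Conversely, a closed form taming $J$ is symplectic, and so is its restriction to any $J$-complex suborbifold.

\begin{definition}
A {\it divisor} in an almost complex orbifold $(M,J)$ is a locally finite family $D=\{D_i\}$ of $J$-complex suborbifolds of real codimension $2$ with normal crossings. That is, for every $x$ the map
\begin{equation}\label{eq:nc}
T_x\longrightarrow \bigoplus_{i:\,x\in D_i} T_x/T_xD_i
\end{equation}
is onto. We write $|D|=\bigcup D_i$.
\end{definition}

\subsection{Centres and their neighbourhoods}

\begin{definition}
A {\it centre} in $M$ is a suborbifold $Z$, together with non-trivial normal subgroups $K_x\subset G_x$ for $x\in Z$, such that in a small chart centred at $x$ we have $Z=V^{K_x}$ and $K_y=K_x$ for all $y\in V^{K_x}$.
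\end{definition}

A centre in $(M,J)$ is $J$-complex. There is a canonical complex splitting $TM|_Z=TZ\oplus N$, where $N_x$ is the sum of the non-trivial isotypic components of the complex $K_x$-module $T_x$. A {\it grading} of $N$ is a decomposition $N=\bigoplus_{a\geq 1}N_a$ into subbundles whose fibres are sums of isotypic components. For instance, we may take $N=N_1$.

A complex linear connection on $p:N\to Z$ gives an almost complex structure $J_N$ on the total space. It is the lift of $J|_{TZ}$ on horizontal vectors and multiplication by $i$ on vertical ones.

\begin{lemma}\label{lem:normal}
Let $D$ be a divisor in $(M,J)$, let $Z$ be a connected centre with a grading, and let $W$ be a neighbourhood of $Z$. There are a tubular neighbourhood of $Z$ modelled on $N$, a Hermitian metric and a unitary connection on each $N_a$, and an almost complex structure $J'$ on $M$ such that:
\begin{enumerate}
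\item near $Z$, each $D_i$ is either $N|_{Z\cap D_i}$ or a graded parallel complex subbundle of $N$;
\item $J'=J_N$ near $Z$, $J'=J$ outside $W$, and $D$ is a divisor in $(M,J')$.
\end{enumerate}
If a given symplectic form tames $J$, we may arrange that it tames $J'$.
\end{lemma}

\begin{proof}
Let $x\in Z\cap D_i$. If $K_x$ acts non-trivially on the line $T_x/T_xD_i$, then $T_xZ\subset T_xD_i$. The fixed sets of $K_x$ in $D_i$ and in $V$ then have the same dimension, so $Z\subset D_i$ near $x$. If $K_x$ acts trivially on this line, then $N_x\subset T_xD_i$ and $D_i$ is transverse to $Z$ at $x$. As $Z$ is connected, the same alternative holds along all of $Z\cap D_i$.

By \eqref{eq:nc}, the $D_i$ are linear subspaces in suitable local coordinates. So locally there is a connection on $TM$ for which they are all totally geodesic. This condition survives convex combinations, hence averaging over the isotropy groups and patching give such a connection on $M$. Its exponential map, restricted to $N$, is our tubular neighbourhood. Near $Z$ it maps $N|_{Z\cap D_i}$ into $D_i$ in the transverse case, and $N\cap TD_i$ into $D_i$ when $Z\subset D_i$. In both cases the dimensions agree, so the image is all of $D_i$ near $Z$.

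For $D_i\supset Z$, the subbundle $N\cap TD_i$ is invariant under the groups $K_x$, hence graded. Let $L_i$ be the quotient line bundle. The graded map $N\to\bigoplus L_i$ is onto by \eqref{eq:nc}. A graded splitting gives $N=N'\oplus\bigoplus L_i$, with $N\cap TD_i=N'\oplus\bigoplus_{j\neq i}L_j$. Choose a metric and a unitary connection on each $L_i$ and on each graded piece of $N'$, and take the direct sum. Then the first claim holds, and the $D_i$ are $J_N$-complex near $Z$.

Along $Z$ we have $J_N=J$. So on a small neighbourhood of $Z$ the endomorphisms $A_s=J+s(J_N-J)$, $0\leq s\leq1$, satisfy $\|1+A_s^2\|<1$. Put
$$
J_s=A_s(-A_s^2)^{-1/2},
$$
where the root is defined by its power series in $1+A_s^2$. Then $J_s^2=-1$, and $J_s$ preserves every subspace preserved by both $J$ and $J_N$. Also $J_s=J$ along $Z$, so on a smaller neighbourhood all the $J_s$ are tamed by the given form. Take $J'=J_\rho$, where $\rho$ is a cut-off function supported there and equal to $1$ near $Z$.
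\end{proof}

\section{Symplectic resolutions}\label{sec:res}

We describe two operations on triples $(M,J,D)$, and then show that together they remove all the isotropy. Before each operation we replace $J$ by the structure $J'$ of Lemma \ref{lem:normal}.

\subsection{Weighted blow-up}

Let $Z$ be a connected centre with a grading. For $\lambda\in\CC$ and $v=\sum v_a\in N$, write $\lambda\cdot v=\sum\lambda^av_a$. Consider the orbifold
$$
\hat N=\big((N\setminus 0)\times\CC\big)/\CC^*,\qquad \lambda(v,t)=(\lambda\cdot v,\lambda^{-1}t),
$$
and the map $\beta:\hat N\to N$, $\beta[v,t]=t\cdot v$. The divisor $E_Z=\{t=0\}$ is the weighted projective bundle $\PP(N)=(N\setminus0)/\CC^*$. The map $\beta$ is smooth and proper, and it is an isomorphism of orbifolds from $\hat N\setminus E_Z$ to $N\setminus 0$. We use it to replace a tubular neighbourhood of $Z$ by its preimage in $\hat N$. The result is the {\it weighted blow-up} $\beta:\hat M\to M$. For $v\in N_x$, the isotropy group of $[v,0]$ is
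\begin{equation}\label{eq:isotropy}
\{(g,\lambda)\in G_x\times\CC^*\ |\ g(\lambda\cdot v)=v\}.
\end{equation}

\begin{proposition}\label{prop:blow}
The orbifold $\hat M$ has an almost complex structure $\hat J$ for which $\beta$ is pseudo-holomorphic, and a divisor $\hat D$ with $E_Z\in\hat D$ and $|\hat D|=\beta^{-1}(|D|\cup Z)$.

Suppose that $Z$ is compact and that a symplectic form $\omega$ tames $J$. Then there is a closed $2$-form $\Omega$, supported in any given neighbourhood of $E_Z$ and K\"ahler on the fibres of $E_Z\to Z$, such that $\hat\omega=\beta^*\omega+\epsilon\,\Omega$ tames $\hat J$ for all small $\epsilon>0$.
\end{proposition}

\begin{proof}
The action of $\CC^*$ preserves the structure $J_N\oplus i$ and has complex orbits, so this structure descends to $\hat N$. The map $(v,t)\mapsto t\cdot v$ is holomorphic on each fibre over $Z$. It preserves horizontal vectors, because the connection respects the grading. Hence $\beta$ is pseudo-holomorphic, and the structure on $\hat N$ glues to $J$.

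Let $\hat D$ consist of $E_Z$ and the strict transforms of the $D_i$, which in $\hat N$ are the sets $\{[v,t]\,|\,v\in D_i\}$. They are well defined by Lemma \ref{lem:normal}. They are complex and have normal crossings, since this is true of their preimages in $(N\setminus0)\times\CC$.

Let $\vartheta$ be the $1$-form on $N\times\CC$ which vanishes on horizontal vectors and equals $\frac12\sum(x\,dy-y\,dx)$ in unitary coordinates on each fibre. It is invariant under $S^1\subset\CC^*$, and its value on the generator of the action is
$$
\mu=\tfrac12\Big(\sum a|v_a|^2-|t|^2\Big).
$$
Each $\CC^*$-orbit in $(N\setminus0)\times\CC$ meets $\{\mu=1\}$ in one $S^1$-orbit. Thus $\hat N=\{\mu=1\}/S^1$, and $d\vartheta$ descends to a closed form $\Omega_0$ on $\hat N$. On each fibre of $\hat N\to Z$ it is the form of a K\"ahler quotient, so it is K\"ahler there. Off $E_Z$ the circle bundle has the section $t>0$, so $\Omega_0=d\gamma$ on $\hat N\setminus E_Z$. Take a cut-off function $\rho$ equal to $1$ near $E_Z$. Let $\Omega$ be $d(\rho\gamma)$, extended by $\Omega_0$ over $E_Z$.

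For every tangent vector $\xi$ we have
$$
\beta^*\omega(\xi,\hat J\xi)=\omega(\beta_*\xi,J\beta_*\xi)\geq 0 .
$$
If equality holds and $\xi\neq0$, then $\beta_*\xi=0$. In that case $\xi$ is based at a point of $E_Z$ and is tangent to a fibre of $\hat N\to Z$, so $\Omega(\xi,\hat J\xi)>0$. The unit vectors over the support of $\Omega$ with $\Omega(\xi,\hat J\xi)\leq0$ therefore form a compact set on which $\beta^*\omega(\xi,\hat J\xi)$ is positive. The last claim follows.
\end{proof}

\subsection{Removing isotropy along a divisor}

Suppose now that the connected centre $Z$ is a member of $D$. Then $N$ is a line bundle. The action on $N_x$ identifies $K_x$ with the group $\mu_m$ of $m$-th roots of unity, and shows that $K_x$ is central in $G_x$.

The group $G_x/K_x$ acts on $N^{\otimes m}$ over a chart. With these smaller groups, the total space of $N^{\otimes m}$ is an effective orbifold. The map $v\mapsto v^{\otimes m}$ is a homeomorphism of the underlying spaces, and an isomorphism of orbifolds off $Z$. Gluing by this map gives a new orbifold structure $\bar M$ on the space $M$, with isotropy groups $G_x/K_x$ along $Z$. We call $\bar M$ the {\it smoothing} of $M$ along $Z$ (compare \cite{Chen} in dimension $4$).

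\begin{proposition}\label{prop:smooth}
The structure $J$ on $M\setminus Z$ extends to an almost complex structure $\bar J$ on $\bar M$, for which $D$ is a divisor.

Suppose that $Z$ is compact and that a symplectic form $\omega$ tames $J$. Then $\bar J$ is tamed by a symplectic form $\bar\omega$ which equals $\omega$ outside any given neighbourhood of $Z$ and satisfies $[\bar\omega]=[\omega]$.
\end{proposition}

\begin{proof}
With the induced connection on $N^{\otimes m}$, the map $v\mapsto v^{\otimes m}$ carries $J_N$ to $J_{N^{\otimes m}}$, and $N|_{Z\cap D_i}$ to $N^{\otimes m}|_{Z\cap D_i}$. This proves the first claim.

Let $r=|v|$ and let $\theta$ be the real connection form on $N\setminus0$, so that $d\theta=p^*F$ for a $2$-form $F$ on $Z$. For a function $f(r)$, put
$$
\omega_f=p^*(\omega|_Z)+d(f\theta)=p^*(\omega|_Z)+f\,p^*F+f'\,dr\wedge\theta .
$$
The horizontal and vertical spaces are orthogonal for $\omega_f$. So on $N\setminus 0$ it tames $J_N$ wherever $f$ is small and $f'>0$. The form $\omega_{r^2}$ is smooth on $N$ and tames $J_N$ along $Z$ too.

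We first make $\omega$ equal to $\omega_{r^2}$ near $Z$. The difference $\omega_{r^2}-\omega$ is closed and pulls back to zero on $Z$. The radial homotopy formula gives $\omega_{r^2}-\omega=d\alpha$ with $|\alpha|\leq Cr$. Choose $r_0$ such that both forms tame $J=J_N$ on the compact set $\{r\leq r_0\}$. Since $\int_0^{r_0}dr/r=\infty$, for any $\delta>0$ there is a function $\rho(r)\in[0,1]$, equal to $1$ near $0$ and to $0$ near $r_0$, with $|r\rho'|\leq\delta$. In
$$
\omega+d(\rho\alpha)=(1-\rho)\,\omega+\rho\,\omega_{r^2}+\rho'\,dr\wedge\alpha
$$
the last term is $O(\delta)$. Hence this form tames $J$ for small $\delta$.

So we may assume that $\omega=\omega_{r^2}$ on $\{r\leq r_1\}$, with $r_1$ small. Choose $f$ with $f=r^{2m}$ near $0$, $f=r^2$ near $r_1$, and $f'>0$ for $r>0$. Let $\bar\omega$ be $\omega_f$ on $\{r\leq r_1\}$ and $\omega$ elsewhere. The radius and the connection form of $N^{\otimes m}$ are $\bar r=r^m$ and $\bar\theta=m\theta$. Near $Z$ we thus have $f\theta=\bar r^2\bar\theta/m$, so $\bar\omega$ is smooth on $\bar M$ and tames $\bar J$.

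Finally, replace $f$ by a function which is $0$ near $0$ and $r^2$ near $r_1$. The resulting closed form is smooth for both structures, and is cohomologous to $\omega$ on $M$ and to $\bar\omega$ on $\bar M$. It defines the same singular class for both. Indeed, the forms which near $Z$ are pulled back from $Z$ give a fine resolution of the constant sheaf, contained in both de Rham complexes.
\end{proof}

\subsection{Characters and the removal of isotropy}

\begin{definition}
A {\it character} of $M$ is a family of homomorphisms $G_x\to S^1$, $x\in M$, such that in a small chart $V/G_x$ the homomorphism at $y\in V$ is the restriction to $G_y\subset G_x$ of the homomorphism at $x$. For a finite list of characters $\chi=(\chi_1,\ldots,\chi_k)$ of an almost complex orbifold, put
$$
K_x(\chi)=\bigcap_j\ker\chi_j\subset G_x,\qquad d_\chi(x)=\dim_\CC T_x^{K_x(\chi)}.
$$
The list is {\it faithful} if $K_x(\chi)=1$ for all $x$.
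\end{definition}

If $\dim M=2n$, then $\chi$ is faithful exactly when $d_\chi\equiv n$. For the empty list $K_x=G_x$, so it is faithful exactly when $M$ is a manifold.

\begin{lemma}\label{lem:centre}
If $d_\chi\geq d$ everywhere and $d<n$, then $\{d_\chi=d\}$, with the groups $K_x=K_x(\chi)$, is a centre (possibly empty).
\end{lemma}

\begin{proof}
In a linear chart centred at $x$, the group $K_y$ is the stabilizer of $y$ in $K_x$. Its fixed space contains $T_x^{K_x}$ and the vector $y$. So $d_\chi(y)\geq d_\chi(x)$, with equality if and only if $y\in V^{K_x}$, and then $K_y=K_x$. This shows that $\{d_\chi=d\}$ is closed and has the required local form.
\end{proof}

The connected components of a centre form a locally finite family of disjoint closed sets. We may therefore operate on all of them at once, inside disjoint and locally finite neighbourhoods.

\begin{proposition}\label{prop:algorithm}
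Any almost complex orbifold $M$ can be turned into a manifold by weighted blow-ups and smoothings. Only finitely many of them take place over each compact subset of $M$.
\end{proposition}

\begin{proof}
{\it Step 1. We produce a faithful list of characters.} Start with the empty list. Suppose that $d_\chi\geq d$ with $d<n$, and blow up $Z=\{d_\chi=d\}$ with the grading $N=N_1$. The characters of $M$ lift to $\hat M$: on the groups \eqref{eq:isotropy} we put $\chi_j(g,\lambda)=\chi_j(g)$.

There is one more character, equal to $(g,\lambda)\mapsto\lambda$ on $E_Z$ and trivial elsewhere. It satisfies the compatibility condition, because an element $(g,\lambda)$ which fixes a point $(v,t)$ with $t\neq0$ has $\lambda=1$. Add it to the list.

The kernel of the new list at $[v,0]$ is $\{(g,1)\,|\,g\in K_x,\ gv=v\}$. It acts trivially on the directions of $T_xZ$ and on the direction of $t$. So the new list has $d_\chi\geq d+1$ everywhere. After $n$ such rounds we have a faithful list.

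\medskip
{\it Step 2. We shorten a faithful list.} Let $(\chi,\psi)$ be faithful, where $\psi$ is its last character, and write $K_x=K_x(\chi)$. We shall modify the orbifold so that $\chi$ alone is faithful. Suppose that $d_\chi\geq d$ with $d<n$, and let $Z$ be a component of $\{d_\chi=d\}$.

Along $Z$, the character $\psi$ maps $K_x$ isomorphically onto $\mu_m$, for some $m\geq2$. Let $\kappa:\mu_m\to K_x$ be the inverse. Since $K_x$ is normal and $\psi$ is invariant under conjugation, $K_x$ is central. For $1\leq a\leq m-1$, let $N_a$ be the subbundle on which each $\kappa(\zeta)$ acts as $\zeta^a$. Blow up $Z$ with this grading. The central subgroup
$$
R=\{(\kappa(\zeta),\zeta^{-1})\ |\ \zeta\in\mu_m\}\subset G_x\times\CC^*
$$
acts by $(v,t)\mapsto(v,\zeta t)$. So $E_Z$ is a centre with group $R$, and we smooth along it. The new isotropy groups are the quotients of \eqref{eq:isotropy} by $R$. The characters
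$$
\chi_j(g,\lambda)=\chi_j(g),\qquad \psi'(g,\lambda)=\psi(g)\lambda
$$
are trivial on $R$. They therefore define characters of the new orbifold, equal to the old ones off $E_Z$.

Each coset of $R$ in $K_x\times\CC^*$ has a unique representative $(1,\lambda)$. Hence the new kernel of $\chi$ at $[v,0]$ is
$$
\{\lambda\in\CC^*\ |\ \lambda\cdot v=v\}=\mu_b,\qquad b=\gcd\{a\ |\ v_a\neq0\}<m .
$$
The character $\psi'$ is injective on this group, so $(\chi,\psi')$ is faithful. The group acts trivially on $T_xZ$, so we still have $d_\chi\geq d$. Moreover, the kernels over $Z$ now have order less than $m$.

Repeat this on the components of the new set $\{d_\chi=d\}$ which lie over $Z$. After at most $m-1$ rounds there are none. Doing so for every component $Z$, we reach $d_\chi\geq d+1$. By induction on $d$, the list $\chi$ becomes faithful.

\medskip
Apply Step 1, and then Step 2 until the list is empty. All the maps are proper, so each round has finitely many operations over a given compact set. The number of rounds over that set is also finite.
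\end{proof}

\subsection{The resolution theorem}

\begin{theorem}\label{thm:main}
Let $(M,\omega)$ be a connected symplectic orbifold, and let $U$ be a neighbourhood of its singular set $\Delta$. There are a smooth symplectic manifold $(\tilde M,\tilde\omega)$ and a proper continuous surjection $\pi:\tilde M\to M$ with the following properties, where $E=\pi^{-1}(\Delta)$.
\begin{itemize}
\item[(a)] $\pi$ maps $\tilde M\setminus E$ diffeomorphically onto $M\setminus\Delta$.
\item[(b)] $E$ is a locally finite union of properly embedded submanifolds of codimension $2$ with normal crossings. Over each compact component of $\Delta$, these submanifolds and all their intersections are symplectic.
\item[(c)] $\tilde\omega=\pi^*\omega$ outside $\pi^{-1}(U)$.
\item[(d)] $\pi$ induces an isomorphism from $\pi_1(\tilde M)$ to the fundamental group of the space underlying $M$.
\end{itemize}
\end{theorem}

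\begin{proof}
In a linear chart, $\Delta$ is a union of subspaces. So its components form a locally finite family of disjoint closed sets. Working in separate neighbourhoods, we may assume that $\Delta$ is connected.

Choose a connected open set $U_1\supset\Delta$ with closure in the interior of $U$, and an almost complex structure $J$ tamed by $\omega$. Apply Proposition \ref{prop:algorithm}, starting with the empty divisor and making all changes over $U_1$. We get an almost complex manifold $(\tilde M,\tilde J)$, a divisor $D$ in it, and a proper surjection $\pi$.

Every centre lies over $\Delta$, which gives (a) and $|D|\subset E$. Off $|D|$ the map $\pi$ is an open embedding of orbifolds, so its image there has no isotropy. Thus $E=|D|$.

The fibre of a weighted blow-up over $x\in Z$ is $\PP(N_x)/G_x$. The weighted projective space $\PP(N_x)$ is simply connected. Each element of $G_x$ has a fixed point in it, namely an eigenvector in some $N_a$. So the quotient is simply connected, by Armstrong's theorem \cite{Arm}. By Smale's theorem \cite{Smale}, a proper surjection between connected locally compact polyhedra induces an isomorphism on $\pi_1$ if its fibres are connected, simply connected and locally contractible. Smoothings do not change the space. This gives (d) over each connected relatively compact open subset of $M$, and hence over $M$.

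If $\Delta$ is compact, there are finitely many operations and all the centres are compact. Propositions \ref{prop:blow} and \ref{prop:smooth} then give a symplectic form which tames $\tilde J$ and satisfies (c). The members of $D$ and their intersections are $\tilde J$-complex, so (b) holds.

Suppose now that $\Delta$ is not compact. The set $\pi^{-1}(\bar U_1)$ is closed, connected and non-compact. It lies in the interior of a connected, properly embedded submanifold with boundary $Q\subset\pi^{-1}(U)$ of codimension $0$. Let $B$ be the closure of $\tilde M\setminus Q$. As $Q$ is connected and non-compact, Gromov's $h$-principle \cite{Gromov}, \cite[Section 7.2]{EM} applies relative to $B$. It says that if an open, diffeomorphism invariant relation on $\tilde M$ has a formal solution which is holonomic near $B$, then it has a solution agreeing with it near $B$.

Represent the class $\pi^*[\omega]$ by a closed form $\sigma$. Off $E$ it differs from $\pi^*\omega$ by an exact form. Cutting off a primitive, we may take $\sigma=\pi^*\omega$ near $B$. A partition of unity also gives a form $\eta$, not necessarily closed, which tames $\tilde J$ and equals $\pi^*\omega$ near $B$.

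On the cotangent bundle $q:T^*\tilde M\to\tilde M$, let $\Theta=q^*\sigma+d\lambda_{\rm can}$. Consider the maps $f:\tilde M\to T^*\tilde M$ for which $f^*\Theta$ is non-degenerate. This relation is open and invariant under diffeomorphisms of the source. The bundle map
$$
T\tilde M\to T\tilde M\oplus T^*\tilde M,\qquad \xi\mapsto\big(\xi,\tfrac12\iota_\xi(\eta-\sigma)\big),
$$
over the zero section pulls $\Theta$ back to $\eta$. It is thus a formal solution, and it is holonomic near $B$. For the solution $f$ given by the $h$-principle, $\tilde\omega=f^*\Theta$ is symplectic and satisfies (c).
\end{proof}

\begin{remark}
The theorem applies to the quotient of a symplectic manifold by any finite group of symplectomorphisms. It also applies to the reduction of a Hamiltonian action of a compact group at any regular value of the moment map. The corresponding result in \cite{NP2} requires the stabilizer of that value to be a torus.
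\end{remark}

\section{The Lefschetz property and formality of resolutions}\label{sec:lef}

In this section all orbifolds are compact. For a connected oriented $Y$ of dimension $2n$ with a class $\omega\in H^2(Y)$, and for $k\leq n$, put
$$
\delta_k(Y)=\dim\ker\big(\omega^{n-k}:H^k(Y)\to H^{2n-k}(Y)\big).
$$
This is the nullity of the {\it Lefschetz pairing} $\int_Y\omega^{n-k}yy'$ on $H^k(Y)$. The {\it Lefschetz property} is the vanishing of all the $\delta_k$. It passes to products, by the representation theory of $\mathfrak{sl}_2$. It also passes to quotients by finite groups preserving $\omega$.

\subsection{Cohomology of weighted blow-ups}

For ordinary blow-ups, a result of the following kind is due to Cavalcanti \cite{Cav2}. The statement is cohomological, so $Z$ may be any suborbifold whose normal bundle is a graded complex bundle.

\begin{lemma}\label{lem:lef}
Let $(Z,\omega)$ be a connected symplectic orbifold with the Lefschetz property, and let $N\to Z$ be a graded complex bundle of rank $c\geq1$.
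\begin{enumerate}
\item If $u\in H^2(\PP(N))$ is a K\"ahler class on the fibres, then $(\PP(N),\omega+\epsilon u)$ has the Lefschetz property for small $\epsilon>0$.
\item Suppose that $Z\subset (Y,\omega)$ has normal bundle $N$, and let $\hat Y$ be the weighted blow-up. Let $u$ be the class of a form supported near $E_Z$ and K\"ahler on the fibres of $E_Z\to Z$. Then, for the class $\beta^*\omega+\epsilon u$ with $\epsilon>0$ small, $\delta_k(\hat Y)\leq\delta_k(Y)$. The same holds if several disjoint such $Z$ are blown up at once.
\end{enumerate}
\end{lemma}

\begin{proof}
The classes $1,u,\ldots,u^{c-1}$ restrict to a basis of the cohomology of each fibre of $\PP(N)\to Z$. By the Leray--Hirsch theorem, $H^k(\PP(N))=\bigoplus_{j=0}^{c-1}u^jH^{k-2j}(Z)$. For $z\in H^*(Z)$, the integral $\int u^lz$ vanishes if $l<c-1$, for degree reasons. If $l=c-1$ it equals $A\int_Zz$, with $A\neq0$. Let $2n$ be the dimension of $\PP(N)$. The Lefschetz pairing in degree $k$ is
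\begin{equation}\label{eq:pairing}
Q_\epsilon(u^iz,u^jz')=\sum_l\binom{n-k}{l}\epsilon^l\int u^{i+j+l}\omega^{n-k-l}zz' .
\end{equation}
Rescale the summand $u^jH^{k-2j}(Z)$ by $\epsilon^{j-(c-1)/2}$ and let $\epsilon\to0$. Only the term with $i+j+l=c-1$ survives. The limit is $A$ times the Lefschetz pairing of $Z\times\CC\PP^{c-1}$, with $u$ in the role of the hyperplane class $h$. This limit is non-degenerate, which proves the first claim.

For the second, let $2n=\dim Y$. The map $\beta^*$ is injective by Poincar\'e duality, and $H^*(\hat Y,E_Z)=H^*(Y,Z)$. Hence $H^*(\hat Y)/H^*(Y)\cong H^*(E_Z)/H^*(Z)$, and
$$
H^k(\hat Y)=H^k(Y)\oplus\bigoplus_{j=1}^{c-1}u^jH^{k-2j}(Z).
$$
Here $u^jz$ is defined on the tubular neighbourhood and extended by zero. On $H^k(Y)$, the pairing $Q_\epsilon$ tends to the Lefschetz pairing of $Y$. If $c=1$ there are no other summands.

If $c\geq2$, then $u$ is a multiple of the Thom class of $E_Z$, and a non-zero multiple since $u|_{E_Z}\neq0$. So for $l\geq 1$ the integral $\int_{\hat Y}u^lz$ vanishes if $l<c$, and equals $A'\int_Zz$ with $A'\neq0$ if $l=c$. Leave $H^k(Y)$ unchanged and rescale $u^jH^{k-2j}(Z)$ by $\epsilon^{j-c/2}$. By \eqref{eq:pairing} with $i=0$, the pairing between $H^k(Y)$ and the other summands becomes $O(\epsilon^{c/2})$. On the other summands only the term with $i+j+l=c$ survives. The limit there is $A'$ times the Lefschetz pairing on $H^{k-2}(Z\times\CC\PP^{c-2})$, with $u^jz$ corresponding to $h^{j-1}z$. So the whole limit has nullity $\delta_k(Y)$, and nullity is upper semicontinuous.

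Disjoint suborbifolds $Z$ contribute mutually orthogonal summands, and the argument is the same.
\end{proof}

\subsection{Twisted sectors}

For $s\geq1$, let $M^{(s)}$ be the space of pairs $(x,[\bg])$, where $x\in M$ and $\bg\in G_x^s$ is taken up to simultaneous conjugation. Over a chart $V/G$ it is
$$
\{(y,\bg)\in V\times G^s\ |\ g_jy=y\ \text{for all } j\}/G .
$$
It is a compact orbifold, not necessarily effective, on which the pull-back of $\omega$ is symplectic. For a suborbifold $Z$, we write $Z^{(s)}$ for the part lying over $Z$.

\begin{definition}
A {\it twisted sector} of $M$ is a connected component of some $M^{(s)}$ on which $\bg\neq(1,\ldots,1)$.
\end{definition}

Deleting a repeated entry of $\bg$ gives an isomorphism of sectors over $M$. So there are finitely many twisted sectors up to isomorphism.

\begin{theorem}\label{thm:lef}
Let $(M,\omega)$ be a compact connected symplectic orbifold whose twisted sectors have the Lefschetz property. The resolution of Theorem \ref{thm:main} can be chosen so that $\delta_k(\tilde M)\leq\delta_k(M)$ for all $k$. In particular, $\tilde M$ has the Lefschetz property if $M$ has it.
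\end{theorem}

\begin{proof}
We show that each operation, with $\epsilon$ small in the case of a blow-up, preserves the hypothesis on the sectors and does not increase $\delta_k$. Let $Z$ be its centre, and let $m=|K_x|$.

Consider the points $(x,[\bg,\mathbf{k}])\in M^{(s+m)}$ such that $x\in Z$ and $\mathbf{k}$ lists the elements of $K_x$. By the definition of a centre they form an open and closed set, which is therefore a union of twisted sectors. Its quotient by the permutations of $\mathbf{k}$ is the space $Z^{(s)}$. So every component of $Z^{(s)}$ has the Lefschetz property. Taking $s=0$, so does $Z$.

Suppose that the operation is a weighted blow-up. Lemma \ref{lem:lef} gives $\delta_k(\hat M)\leq\delta_k(M)$. Over a chart of $Z$, the space $\hat N^{(s)}$ is
$$
\{(v,t,\bg,\bl)\ |\ v\neq0,\ g_j(\lambda_j\cdot v)=v,\ \lambda_j^{-1}t=t\ \text{for all } j\}/(G\times\CC^*).
$$
The tuple of roots of unity $\bl$ is locally constant. For fixed $\bl$, the equations on $v$ define a graded subbundle $N^{\bl}$ of the pull-back of $N$ to each component of $Z^{(s)}$.

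If some $\lambda_j\neq1$, then $t=0$, and the sector is $\PP(N^{\bl})$. If all $\lambda_j=1$, then $N^{\bl}$ is the normal bundle of $Z^{(s)}$ in $M^{(s)}$. A twisted sector of this kind is the weighted blow-up of a twisted sector of $M$ along the components of $Z^{(s)}$ which it contains. In both cases Lemma \ref{lem:lef} gives the Lefschetz property for small $\epsilon$. There are finitely many sectors, so one $\epsilon$ serves for all.

Suppose that the operation is a smoothing. Neither the space nor the symplectic class changes, so neither does $\delta_k$. A sector of $\bar M$ lying over $Z$ is a component of $Z^{(s)}/\mu_m^s$, where $\mu_m=K_x$ acts on each entry of $\bg$ by multiplication. It therefore has the Lefschetz property.

In any other twisted sector of $\bar M$, the entries of a tuple over $x\in Z$ act trivially on $N_x^{\otimes m}$. Each entry has a unique lift to $G_x$ acting trivially on $N_x$. So the natural map $M^{(s)}\to\bar M^{(s)}$ is a continuous bijection, hence a homeomorphism, between the unions of the twisted sectors not lying over $Z$. It respects the symplectic classes, which are pulled back from $M$. This completes the proof.
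\end{proof}

The hypothesis on the sectors is automatic if $\dim\Delta\leq2$, and so in particular for isolated singularities. For a quotient $X/G$ by a finite group, it holds if the components of the fixed sets $X^H$, $H\neq1$, have the Lefschetz property. We do not know whether it can be dropped.

\subsection{Formality}

Milivojevi\'c, Stelzig and Zoller \cite[Theorem A]{MSZ} proved that a rational Poincar\'e duality space is formal if it receives a map from a formal space which is onto in top rational homology. A resolution has degree one, so their theorem has the following consequence. It takes the place of the result on $a$-Massey products in \cite{CFM}.

\begin{proposition}
If a compact connected symplectic orbifold is not formal, then neither is its resolution. \qed
\end{proposition}

\section{Examples}\label{sec:ex}

We now determine the possible second Betti numbers of examples like that of \cite{CFM}. As in \cite{BT,Cav2}, we use a Massey product which involves the exceptional class of a blow-up. Here, however, both the ambient manifold and the submanifold are K\"ahler. The non-formality comes from a Hopf invariant of the embedding.

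Let $Y$ be a smooth Fano threefold of Picard number one, index one and degree $22$ (see \cite{IP}). It is simply connected and has the integral homology groups of $\CC\PP^3$. The class $h=c_1(Y)$ generates $H^2(Y;\ZZ)$, and $h^3=22$, $h\,c_2(Y)=24$. Let
$$
X=S^2\times Y,
$$
with a K\"ahler form $\omega$ in the class $a+h$, where $a$ is the positive generator of $H^2(S^2;\ZZ)$.

Let $C$ be a complex curve of genus $g\geq1$. Choose $13$ points on $C\times\{0\}$ and $13$ on $C\times\{\infty\}$, all in distinct fibres of $C\times\CC\PP^1\to C$. Let $S$ be the blow-up of $C\times\CC\PP^1$ at these points, with exceptional curves $E_i$. Write $F$ for the class of a fibre and $\sigma$ for that of $C\times\{{\rm pt}\}$. Put
$$
w=2\sigma+23F-\sum_{i=1}^{26}E_i=\sigma_0+\sigma_\infty+23F,
$$
where $\sigma_0$ and $\sigma_\infty$ are the strict transforms of the two chosen sections. Then
$$
w^2=66,\quad w\sigma_0=w\sigma_\infty=10,\quad wF=2,\quad wE_i=w(F-E_i)=1 .
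$$
Any other irreducible curve meets $F$ positively and $\sigma_0,\sigma_\infty$ non-negatively. By the Nakai--Moishezon criterion, $w$ is the class of a K\"ahler form $\omega_S$.

Choose a map $C\to S^1$ which is non-zero on $H^1$. Define $\phi$ as the composition
$$
S\longrightarrow C\times\CC\PP^1\longrightarrow S^1\times S^2\longrightarrow S^3\longrightarrow S^2,
$$
where the third map has degree one and the last is the Hopf map. Then $\phi^*a=0$. The generator of $H^3(S^3)$ pulls back to a non-zero class $\tau\in H^3(S)$.

\begin{lemma}\label{lem:embed}
There is a symplectic embedding $(S,\omega_S)\hookrightarrow(X,\omega)$ whose projection to $S^2$ is homotopic to $\phi$.
\end{lemma}

\begin{proof}
We have $Y\simeq S^2\cup e^4\cup e^6$, and the attaching map of $e^4$ has Hopf invariant $\pm22$. So the homotopy fibre of $h:Y\to\CC\PP^\infty$ is $2$-connected, with $\pi_3=\ZZ_{22}$. The only obstruction to lifting $w:S\to\CC\PP^\infty$ to $Y$ is then a multiple of $w^2$ in $H^4(S;\ZZ_{22})$, and it vanishes. Let $f:S\to Y$ be a lift, and put $\Phi=(\phi,f)$. Then $\Phi^*[\omega]=w$.

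Since $U(4)/U(2)$ is $4$-connected, there is a unitary monomorphism $TS\to\Phi^*TX$. It pulls $\omega$ back to $\omega_S$. Let $\nu$ be its cokernel. We have $\Phi^*c_1(X)=w$ and $\Phi^*c_2(X)=\frac{24}{22}w^2=72$. Also $c_1(S)=2\sigma+(2-2g)F-\sum E_i$ and $c_2(S)=30-4g$. Therefore
\begin{equation}\label{eq:chern}
c_1(\nu)=(2g+21)F,\qquad c_2(\nu)=72-(30-4g)-2(2g+21)=0 .
\end{equation}

By the Smale--Hirsch theorem, the monomorphism is homotopic to the differential of an immersion with transverse double points. As $\Phi^*(ah)=0$ and $\Phi^*h^2=66$, the class $\Phi_*[S]$ is dual to $3ah$, whose square is zero. This self-intersection equals $c_2(\nu)$ plus twice the signed number of double points, so that number is zero. Since $S$ is connected and $X$ is simply connected of dimension $8$, the Whitney trick gives a regular homotopy to an embedding $\Phi_0$.

We finish with Gromov's embedding theorem \cite{Gromov}, \cite[Theorem 12.1.1]{EM}. It states that an embedding $\Phi_0$ of a closed symplectic manifold, of codimension at least $4$, is isotopic to a symplectic embedding under two conditions. These are that $\Phi_0^*[\omega]=[\omega_S]$, and that $d\Phi_0$ is homotopic through monomorphisms to one which pulls $\omega$ back to $\omega_S$. Both hold by construction.
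\end{proof}

\begin{theorem}\label{thm:example}
For every $b\geq3$ and $g\geq1$ there is a simply connected compact symplectic $8$-manifold with $b_2=b$ and $b_3=2g$ which has the Lefschetz property and is not formal. Every simply connected compact symplectic $8$-manifold with the Lefschetz property and $b_2\leq2$ is formal.
\end{theorem}

\begin{proof}
The last assertion follows from \cite{Cav1}. It is shown there that a simply connected compact $8$-manifold is formal if $b_2=1$, or if $b_2=2$ and multiplication by some class of degree $4$ is an isomorphism $H^2\to H^6$.

Let $\tilde X$ be the symplectic blow-up \cite{McDuff} of $X$ along the submanifold $S$ of Lemma \ref{lem:embed}. Let $e$ be a Thom form of the exceptional divisor, supported over a tubular neighbourhood $T$ of $S$. Then $\tilde X$ is simply connected and
$$
H^k(\tilde X)=H^k(X)\oplus e\,H^{k-2}(S),
$$
so $b_2=3$, $b_3=2g$ and $b_4=30$. The symplectic class is $[\omega]-\epsilon[e]$. Both $X$ and $S$ are K\"ahler, so by Lemma \ref{lem:lef} the manifold $\tilde X$ has the Lefschetz property for small $\epsilon$. We shall use the standard formulas
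\begin{equation}\label{eq:e}
\int_{\tilde X}e^2z=-\int_Sz,\qquad \int_{\tilde X}e^3z'=-\int_Sc_1(\nu)z',
\end{equation}
for $z\in H^4(S)$ and $z'\in H^2(S)$.

Represent $a$ by the pull-back of an area form on $S^2$, so that $a\wedge a=0$. On $T$ we can write $a=d\alpha$. The form $\alpha\wedge a$ is closed, and its class in $H^3(T)=H^3(S)$ does not depend on $\alpha$, because $a$ is exact on $T$. The same construction on $S\times[0,1]$ shows that this class depends only on the homotopy class of the map $S\to S^2$. For $\phi$, we may pull $\alpha$ back from $S^3$. As the Hopf map has Hopf invariant one, $[\alpha\wedge a]=\pm\tau$.

On $\tilde X$ we have $e\wedge a=d(e\wedge\alpha)$ and $a\wedge a=0$. So the Massey product $\langle e,a,a\rangle$ is defined and contains $\pm e\tau$. Its indeterminacy is $eH^3(\tilde X)+aH^3(\tilde X)$. Since $H^3(\tilde X)=eH^1(S)$ and $a$ is exact on $T$, the indeterminacy is $e^2H^1(S)$.

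Choose $y\in H^1(S)$ with $\int_S\tau y\neq0$. By \eqref{eq:e}, the class $e\tau$ pairs non-trivially with $ey$. On the other hand, for $x\in H^1(S)$, equations \eqref{eq:chern} and \eqref{eq:e} give
$$
\int_{\tilde X}e^2x\cdot ey=-(2g+21)\int_SF\,xy=0,
$$
because $F$, $x$ and $y$ are all pulled back from the curve $C$. So $e\tau$ is not in the indeterminacy. The Massey product is non-trivial, and $\tilde X$ is not formal \cite{DGMS}.

Finally, blow up $b-3$ points of $\tilde X$. The result is simply connected, with $b_2=b$ and $b_3=2g$. It has the Lefschetz property by Lemma \ref{lem:lef}. It maps to $\tilde X$ with degree one, so by \cite{MSZ} it is not formal.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{AB} M. Abouzaid, S. Bai, Bordism and resolution of singularities, arXiv:2412.04451.

\bibitem{Arm} M. A. Armstrong, The fundamental group of the orbit space of a discontinuous group, {\it Proc. Cambridge Philos. Soc.} {\bf 64} (1968), 299--301.

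\bibitem{BT} I. K. Babenko, I. A. Taimanov, On nonformal simply connected symplectic manifolds, {\it Siberian Math. J.} {\bf 41} (2000), 204--217.

\bibitem{Bergh} D. Bergh, Functorial destackification of tame stacks with abelian stabilisers, arXiv:1409.5713.

\bibitem{BR} D. Bergh, D. Rydh, Functorial destackification and weak factorization of orbifolds, arXiv:1905.00872.

\bibitem{Cav1} G. R. Cavalcanti, Formality of $k$-connected spaces in $4k+3$ and $4k+4$ dimensions, {\it Math. Proc. Cambridge Philos. Soc.} {\bf 141} (2006), 101--112.

\bibitem{Cav2} G. R. Cavalcanti, The Lefschetz property, formality and blowing up in symplectic geometry, {\it Trans. Amer. Math. Soc.} {\bf 359} (2007), 333--348.

\bibitem{CFM} G. R. Cavalcanti, M. Fern\'andez, V. Mu\~noz, Symplectic resolutions, Lefschetz property and formality, {\it Adv. Math.} {\bf 218} (2008), 576--599.

\bibitem{Chen} W. Chen, Resolving symplectic orbifolds with applications to finite group actions, arXiv:1708.09428.

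\bibitem{DGMS} P. Deligne, P. Griffiths, J. Morgan, D. Sullivan, Real homotopy theory of K\"ahler manifolds, {\it Invent. Math.} {\bf 29} (1975), 245--274.

\bibitem{EM} Y. Eliashberg, N. Mishachev, {\it Introduction to the $h$-principle}, Graduate Studies in Math. 48, Amer. Math. Soc., 2002.

\bibitem{FM} M. Fern\'andez, V. Mu\~noz, An $8$-dimensional nonformal, simply connected, symplectic manifold, {\it Ann. of Math.} {\bf 167} (2008), 1045--1054.

\bibitem{Gromov} M. Gromov, {\it Partial differential relations}, Springer, 1986.

\bibitem{IP} V. A. Iskovskikh, Yu. G. Prokhorov, {\it Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.

\bibitem{MMR} L. Mart\'{\i}n-Merch\'an, J. Rojo, Resolution of $4$-dimensional symplectic orbifolds, arXiv:2003.08191.

\bibitem{McDuff} D. McDuff, Examples of simply-connected symplectic non-K\"ahlerian manifolds, {\it J. Differential Geom.} {\bf 20} (1984), 267--277.

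\bibitem{MSZ} A. Milivojevi\'c, J. Stelzig, L. Zoller, Formality is preserved under domination, arXiv:2306.12364.

\bibitem{MuR} V. Mu\~noz, J. A. Rojo, Symplectic resolution of orbifolds with homogeneous isotropy, arXiv:1805.01160.

\bibitem{NP1} K. Niederkr\"uger, F. Pasquotto, Resolution of symplectic cyclic orbifold singularities, {\it J. Symplectic Geom.} {\bf 7} (2009), 337--355.

\bibitem{NP2} K. Niederkr\"uger, F. Pasquotto, Desingularisation of orbifolds obtained from symplectic reduction at generic coadjoint orbits, arXiv:0902.0149.

\bibitem{Satake} I. Satake, On a generalization of the notion of manifold, {\it Proc. Nat. Acad. Sci. USA} {\bf 42} (1956), 359--363.

\bibitem{Smale} S. Smale, A Vietoris mapping theorem for homotopy, {\it Proc. Amer. Math. Soc.} {\bf 8} (1957), 604--610.

\end{thebibliography}
}

\end{document}
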